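\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\mathbb{G}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\Ei}{\mathbb{E}_\infty}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ai}{\mathfrak{a}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\title{Higher real $K$-theories are the universal periodic theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

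\begin{document}

\begin{abstract}
We prove a dichotomy for $K(h)$-local $\Ei$-rings at every prime and every height. Such a ring either detects the whole image of $J$ (at the prime $2$, in the stems $8k-1$), or it is periodic and is a module retract of a finite product of algebras over higher real $K$-theories. The second case occurs exactly when some multiple of the universal real vector bundle is orientable.

It follows that the Duan--Li--Shi vanishing lines, and the orientations and periods of higher real $K$-theories, pass to every periodic $K(h)$-local $\Ei$-ring. No such ring detects a stable class that all the higher real $K$-theories miss. The main new ingredient is a rigidity theorem: an element of infinite order in the Morava stabilizer group fixes no nonzero class of nonzero degree in Lubin--Tate theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main theorem}

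Fix a prime $p$ and a height $h\geq1$. Let $E=E_h$ be the Lubin--Tate spectrum of the Honda formal group over $\mathbb F_{p^h}$. It has an $\Ei$-action of $\G=\St\rtimes\Gal(\mathbb F_{p^h}/\mathbb F_p)$, where $\St$ is the automorphism group of the formal group, and $E^{h\G}$ is the $K(h)$-local sphere \cite{DH}. The \emph{higher real $K$-theories} are the spectra $E^{hG}$ for finite $G\subset\G$.

Three properties make these theories effective tools. First, they are periodic. This is a key step in the solution of the Kervaire invariant problem \cite{HHR}, and explicit periods at $p=2$ are given in \cite{DHLLSWX}. Second, their homotopy fixed point spectral sequences have horizontal vanishing lines in known positions. At $p=2$, Duan, Li, and Shi \cite{DLS} placed these lines in filtrations
\[
N_{h,C_{2^n}}=2^{h+n}-2^n+1,\qquad N_{h,Q_8}=2^{h+3}-7 .
\]
Third, a fixed multiple of every real vector bundle is $E^{hG}$-orientable \cite{KW,BC,DLS}.

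The price is that $E^{hG}$ sees only part of the $K(h)$-local sphere. One may ask whether the price is necessary. Is there a periodic multiplicative theory of height $h$ which sees more? Are the three properties related for rings that are not given as fixed points of a finite group? We answer these questions for all $K(h)$-local $\Ei$-rings, with no finiteness or evenness hypothesis.

For $k\geq1$, let $J_k$ be the $p$-primary image of the $J$-homomorphism in $\pi_{2(p-1)k-1}S^0$ if $p$ is odd, and in $\pi_{8k-1}S^0$ if $p=2$. We write $\otimes$ for the $K(h)$-local smash product.

\begin{thmx}[Dichotomy]\label{thm:A}
The following conditions on a $K(h)$-local $\Ei$-ring $R$ are equivalent.
\begin{enumerate}
\item $\pi_*R$ contains a unit of nonzero degree.
\item The unit map $\pi_*S^0\to\pi_*R$ kills a nonzero element of some $J_k$.
\item There is an integer $d\geq 1$ such that the $d$-fold direct sum of every real vector bundle is $R$-orientable.
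\item There are finite $p$-subgroups $G_1,\dots,G_r\subset\St$ such that
\[
R\longrightarrow\prod_{a=1}^r R\otimes E^{hG_a}
\]
has an $R$-linear retraction.
\item Every inertia group of $R$ is finite.
\end{enumerate}
The groups $G_a$ can be chosen to be Sylow $p$-subgroups of inertia groups.
\end{thmx}

The inertia groups of $R$ are the stabilizers in $\St$ of the geometric points of the special fiber of $R\otimes E$ (Definition~\ref{def:inertia}). We call $R$ \emph{periodic} if it satisfies these conditions. Thus a single relation in the image of $J$, in an arbitrarily high stem, forces $R$ to be a retract of a product of algebras over higher real $K$-theories.

\subsection{Main results and outline of the paper}

Because of the retraction in Theorem~\ref{thm:A}, results about higher real $K$-theories become results about all periodic rings, with the same constants.

\begin{thmx}[Universality]\label{thm:B}
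Let $R$ be a periodic $K(h)$-local $\Ei$-ring. Let $\Delta$ range over its inertia groups, and let $G$ range over their Sylow $p$-subgroups.
\begin{enumerate}
\item An element of $\pi_*L_{K(h)}S^0$ that vanishes in every $E^{hG}$ vanishes in $R$.
\item Let $p=2$, and let $N$ be the largest of the numbers $N_{h,G}$, where $N_{h,\{1\}}=1$. The $K(h)$-local $E$-based Adams spectral sequence of every $K(h)$-local $R$-module has a strong horizontal vanishing line of filtration $N$.
\item If every $E^{h\Delta}$ has a unit of degree $n$, then $\pi_nR\cdot\pi_{-n}R=\pi_0R$.
\item A vector bundle that is orientable for every $E^{hG}$ is $R$-orientable.
\end{enumerate}
\end{thmx}

As in \cite{DLS}, a strong horizontal vanishing line of filtration $N$ means that the differentials have length at most $N$ and that nothing survives in filtrations $\geq N$. Higher real $K$-theories are themselves periodic. So, taken together, they detect as much as all periodic rings of height $h$ do.

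The theorems apply at every height to the $K(h)$-localization of any $\Ei$-ring that kills a nonzero element of some $J_k$. Examples are the bordism spectra $MSU$, $MSp$, $MString$, and $MO\langle m\rangle$. At height two the conclusion is concrete.

\begin{cor}[Corollary~\ref{cor:two}]
Let $R$ be a $K(2)$-local $\Ei$-ring that kills a nonzero element of some $J_k$. Then every string bundle is $R$-orientable. In particular, $R$ kills the image of $J$ in all stems $\geq7$.
\end{cor}

Killing the first element of the image of $J$ has the strongest effect. Write $\alpha_1=\eta$ when $p=2$. The following is an analogue of the Hopkins--Mahowald theorem that an $\mathbb E_2$-ring with $p=0$ is an $H\mathbb F_p$-module.

\begin{thmx}[Theorem~\ref{thm:alpha}]\label{thm:C}
A $K(h)$-local $\Ei$-ring $R$ in which $\alpha_1=0$ is an $R$-module retract of $R\otimes E$. In particular, it is complex orientable.
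\end{thmx}

Section~\ref{sec:prelim} fixes notation and defines the inertia groups. In Section~\ref{sec:rigid} we prove the algebraic result behind the dichotomy. For a field $L$ as below, $E(L)$ denotes the Lubin--Tate spectrum of the Honda formal group over $L$.

\begin{thmx}[Rigidity, Theorem~\ref{thm:rigid}]\label{thm:D}
Let $L\supset\mathbb F_{p^h}$ be algebraically closed, and let $g\in\St$ have infinite order. If $n\neq0$, then $g$ fixes no nonzero element of $\pi_nE(L)$.
\end{thmx}

For central $g$ this is immediate. For general $g$, we show that an invariant class vanishes along an isogeny class of formal groups with complex multiplication, and that this isogeny class is Zariski dense.

Section~\ref{sec:inertia} combines Theorem~\ref{thm:D} with a cofreeness theorem of Burklund, Schlank, and Yuan \cite{BSY} to show that inertia groups are finite under condition (1) or (2). Section~\ref{sec:split} constructs the retraction from transfers. Section~\ref{sec:lines} treats vanishing lines and periodicity. Section~\ref{sec:orient} treats orientations and completes the proof of Theorem~\ref{thm:A}.

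The closest earlier results that we know concern particular rings. At height one, Hopkins \cite{Hop} described $KO$ and $tmf$ by attaching $\Ei$-cells to the sphere, and Laures \cite{Lau} split spin bordism. Laures and Schuster \cite{LS} studied a splitting of string bordism at height two. Carrick \cite{Car} measured the distance of higher real $K$-theories from complex orientability. The use of power operations to constrain arbitrary $\Ei$-rings follows \cite{MNN,BSY}. Newton polygons along isogeny classes go back to Lubin \cite{Lub} and were studied systematically by Fargues \cite{Far}. The use of elements of trace one comes from the Galois theory of commutative rings \cite{CHR}. Lemma~\ref{lem:power} is the argument of \cite[Theorem~8.4]{DLS}.

\subsection{Open questions and further directions}

We do not improve the constants of \cite{DLS}. Theorem~\ref{thm:B} shows that the uniform bounds for periodic rings are governed by finite subgroups, whatever their optimal values are. Our methods are also strictly $K(h)$-local.

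\begin{quest}
Are conditions (1)--(3) of Theorem~\ref{thm:A} equivalent for $T(h)$-local $\Ei$-rings? Is a $T(h)$-local $\Ei$-ring with a unit of nonzero degree necessarily $K(h)$-local?
\end{quest}

\begin{quest}
The $1$-line of the Adams--Novikov spectral sequence tests whether the inertia groups have dimension zero. Do the higher Greek letter families bound their dimension?
\end{quest}

\section{Preliminaries}\label{sec:prelim}

Write $\St=\OO_D^\times$, where $D$ is the division algebra of quasi-endomorphisms of the Honda formal group $\Gamma$. For $i\geq2$, the group $U_i=1+p^i\OO_D$ is open, normal in $\G$, torsion-free, and pro-$p$. A finite subgroup of $\St$ injects into $\St/U_2$, so we may fix an integer $c$ such that all finite $p$-subgroups of $\St$ have order at most $p^c$. Let $\m\subset\pi_0E$ be the maximal ideal, and let $u\in\pi_2E$ be a unit. A pro-$p$ subgroup of $\St$ acts trivially on $\pi_*E/\m$.

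We use the following facts from \cite{DH} and \cite[Theorem~5.4.4]{Rog}. For closed $H\subset\G$, the ring $E^{hH}$ is the $K(h)$-local colimit of the $E^{hHU_i}$, and $E^{hH}\otimes E$ is the ring $C(\G/H,E)$ of continuous functions. If $H$ is open or finite and $H'\subset H$ is open and normal in $H$, then $E^{hH}\to E^{hH'}$ is an $H/H'$-Galois extension.

By the Hopkins--Ravenel theorem, $L_{K(h)}S^0\to E$ is descendable \cite[Proposition~10.10]{Mat}. A continuous section of $\G\to\G/H$ gives a factorization of the unit map
\begin{equation}\label{eq:factor}
E^{hH}\longrightarrow E\longrightarrow E^{hH}\otimes E .
\end{equation}
Hence $E^{hH}\to E$ is descendable as well.

Throughout, $R$ is a $K(h)$-local $\Ei$-ring, and
\[
A=R\otimes E,\qquad R_H=R\otimes E^{hH}.
\]
If $U_i\subset H$, then $R_H=(R_{U_i})^{h(H/U_i)}$, because $K(h)$-local homotopy fixed points of finite groups agree with homotopy orbits. So for open subgroups $H'\subset H$ there are $R_H$-linear transfers $\tr_{H'}^H\colon R_{H'}\to R_H$. They are transitive and compatible with conjugation. After mapping to $\pi_*A$, the transfer becomes the sum over $H/H'$.

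Choose a tower $\cdots\to M_2\to M_1$ of generalized Moore spectra of type $h$, with compatible units $\iota\colon S^0\to M_j$ and left unital multiplications, such that $X\simeq\lim_j X\wedge M_j$ for all $K(h)$-local $X$ \cite[Section~4 and Proposition~7.10]{HS}. Let
\[
\ai_j=\ker\bigl(\pi_0A\to\pi_0(A\wedge M_j)\bigr),\qquad T_j=\pi_0A/\ai_j .
\]
The multiplication on $M_j$ shows that $\pi_*(A\wedge M_j)$ is a $T_j$-module. It is the colimit of the groups $\pi_*(R_{U_i}\wedge M_j)$, so it is a discrete $\G$-module, and so is $T_j$.

An element $x$ lies in the radical of $\ai_j$ exactly when $A[x^{-1}]\wedge M_j=0$. This condition does not depend on $j$. Denote the common radical by $\n$. It contains $\m$.

\begin{defn}\label{def:inertia}
Let $\K=\pi_0A/\n$. This is an $\mathbb F_{p^h}$-algebra with a discrete action of $\G$. A \emph{point} of $R$ is a ring homomorphism $\xi\colon\K\to L$ to an algebraically closed field. Its \emph{inertia group} is
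\[
\Delta_\xi=\{g\in\G\mid \xi\circ g=\xi\}.
\]
\end{defn}

The inertia group is closed. It lies in $\St$ because it acts trivially on $\mathbb F_{p^h}$. For $R=E^{hH}$ we have $\K=C(\G/H,\mathbb F_{p^h})$, and the inertia groups are the conjugates of $H\cap\St$.

\begin{lem}\label{lem:unit}
An element of $\pi_tR_H$ whose image in $\pi_tA$ is congruent to a unit modulo $\n\pi_tA$ is a unit.
\end{lem}

\begin{proof}
For $x\in\n$, multiplication by $1+x$ is an equivalence on $A\wedge M_1$. It is therefore an equivalence on the $K(h)$-local spectrum $A$. So the given element becomes a unit in $\pi_*A$. Base change along the descendable map $R_H\to A$ is conservative.
\end{proof}

Suppose that a profinite group $Q$ acts discretely on a commutative ring $T$. Then $T$ is integral over $T^Q$, and
\begin{equation}\label{eq:orbits}
\Hom(T,L)/Q=\Hom(T^Q,L)
\end{equation}
for algebraically closed $L$. This is classical for finite $Q$ and follows in general by compactness. In particular, if $U\subset Q$ is open and normal, then the stabilizer in $Q/U$ of $\xi|_{T^U}$ is the image of the stabilizer of $\xi$.

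\begin{lem}\label{lem:trace}
Let a finite group $Q$ act on a commutative ring $T$. For each homomorphism $\xi\colon T\to L$ to an algebraically closed field, choose a subgroup $P_\xi$ of its stabilizer $I_\xi$ whose index in $I_\xi$ is nonzero in $L$. Then
\[
T^Q=\sum_\xi\tr_{P_\xi}^Q(T^{P_\xi}).
\]
\end{lem}

\begin{proof}
Write $P=P_\xi$. The function $\xi\circ\tr_P^Q$ is the sum of the ring homomorphisms $\xi g\colon T^P\to L$ over $g\in Q/P$. By \eqref{eq:orbits}, we have $\xi g=\xi$ on $T^P$ exactly when $g\in I_\xi/P$. So $\xi$ occurs in the sum with nonzero multiplicity. By Dedekind's independence of characters, $\xi\circ\tr_P^Q\neq0$. The right-hand side is therefore an ideal of $T^Q$ that lies in no maximal ideal.
\end{proof}

\section{Invariants in Lubin--Tate theory}\label{sec:rigid}

Let $L\supset\mathbb F_{p^h}$ be algebraically closed. The ring $\pi_0E(L)$ classifies deformations of $\Gamma_L$. The group $\pi_{2m}E(L)$ is the module of sections of $\omega^m$, where $\omega$ is the dual of the Lie algebra of the universal deformation. The odd homotopy groups vanish.

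\begin{thm}\label{thm:rigid}
If $g\in\St$ has infinite order and $n\neq0$, then $g$ fixes no nonzero element of $\pi_nE(L)$.
\end{thm}

Choose a coordinate on the universal deformation, and let $u_i$ be the coefficient of $X^{p^i}$ in its $p$-series. Then $u_0=p$ and $\pi_0E(L)=W(L)[[u_1,\dots,u_{h-1}]]$. Let $v$ be the valuation on an algebraic closure of $W(L)[1/p]$.

The proof rests on the following lemma, which moves a formal group towards the boundary of Lubin--Tate space.

\begin{lem}\label{lem:isogeny}
Let $F$ be a formal group law of height $h$ over the ring of integers of a finite extension of $W(L)[1/p]$. Let $N\geq1$ and $r$ be integers. There is a finite subgroup $C$ of $F$ with $\log_p|C|\equiv r\pmod h$ which has the following property. In any coordinate on $F/C$, the coefficients $u_i$ of $X^{p^i}$ in the $p$-series are nonzero for $i<h$ and satisfy
\[
v(u_i)>Nv(u_{i+1})\qquad(0\leq i\leq h-2).
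\]
\end{lem}

\begin{proof}
We write $s\asymp t$ if $s/t$ is bounded above and below by positive constants that depend only on $F$.

We first show that a nonzero torsion point $y$ of exact order $p^a$ satisfies
\begin{equation}\label{eq:torsion}
v(y)\asymp p^{-ah}.
\end{equation}
There is an $\epsilon>0$ such that $v([p]y)=p^hv(y)$ whenever $v(y)<\epsilon$. Only finitely many torsion points have valuation at least $\epsilon$, since a bounded power of $[p]$ carries them into a disc on which the logarithm is injective. Let $b\geq0$ be minimal with $v([p^b]y)\geq\epsilon$. Then $v([p^b]y)=p^{bh}v(y)$, so $[p^b]y$ is a nonzero member of this finite set. Hence $a-b$ is bounded, and \eqref{eq:torsion} follows.

Let $e_1,\dots,e_h$ be a basis of the Tate module of $F$. For integers $0\leq a_1<\dots<a_h$, let $C$ be generated by the torsion points $p^{-a_l}e_l$. The isogeny $\phi\colon F\to F/C$ satisfies
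\[
v(\phi(y))=\sum_{y'\in y+C}v(y').
\]
The nonzero $p$-torsion points of $F/C$ are the points $\phi(y)$ with
\[
y=\sum_{l\leq i}c_l\,p^{-a_l-1}e_l,\qquad 0\leq c_l<p,\quad c_i\neq0 .
\]
We call $i$ the level of such a point. There are $p^i-p^{i-1}$ points of level $i$.

If $\phi(y)$ has level $i$, then every element of $y+C$ has order at least $p^{a_i+1}$. For $a\geq a_i+1$, exactly $p^{\sum_l\min(a,a_l)}$ of these elements have order at most $p^a$. By \eqref{eq:torsion}, the elements of order $p^a$ contribute to $v(\phi(y))$ at most a constant times
\[
p^{-\sum_l\max(a-a_l,\,0)}.
\]
For $a=a_i+1$ they also contribute at least a constant times this quantity. The quantity decreases by a factor of at least $p$ when $a$ increases by one. Therefore
\[
v(\phi(y))\asymp\nu_i:=p^{-\sum_{l\leq i}(a_i-a_l)},\qquad\text{and}\qquad \nu_i/\nu_{i+1}=p^{\,i(a_{i+1}-a_i)} .
\]

Take all the differences $a_{i+1}-a_i$ to be large. Then points of smaller level have larger valuation, so the Newton polygon of the $p$-series of $F/C$ has a vertex at every $p^i$. Consequently $v(u_i)$ is the sum of the valuations of the points of level greater than $i$. This gives $v(u_i)\asymp\nu_{i+1}$, and the required inequalities follow. Increasing $a_h$ if necessary, we can arrange that $\log_p|C|=\sum a_l$ is congruent to $r$.
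\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Suppose that $x=fu^m$ is fixed by $g$, where $m\neq0$ and $0\neq f\in\pi_0E(L)$. Expand $f$ as a series in $u_0,\dots,u_{h-1}$ with Teichm\"uller coefficients. Let $u_0^{b_0}\cdots u_{h-1}^{b_{h-1}}$ be the monomial with lexicographically smallest exponent that occurs, and choose $N>\sum b_i$. At a deformation satisfying the inequalities of Lemma~\ref{lem:isogeny}, this monomial has strictly smaller valuation than all the others. So $f$ does not vanish at such a deformation. We will find one at which $f$ must vanish.

Choose a maximal subfield $K\subset D$ containing $g$. Let $F$ be a Lubin--Tate formal $\OO_K$-module over a finite extension of $W(L)$. It has height $h$, and $\OO_K$ acts on its Lie algebra through an embedding of $K$. By the Skolem--Noether theorem there is a $K$-equivariant quasi-isogeny $j\colon F_L\to\Gamma_L$.

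Apply Lemma~\ref{lem:isogeny} with $r$ equal to the height of $j$. The induced quasi-isogeny $(F/C)_L\to\Gamma_L$ has height divisible by $h$. After multiplication by a power of $p$ it has height zero, so it is an isomorphism. This makes $F/C$ a deformation of $\Gamma_L$.

The automorphism $g\in\OO_K^\times$ of $F$ permutes the finitely many subgroups of order $|C|$. So some power $g^e$ with $e\geq1$ preserves $C$. It induces an automorphism of $F/C$ which lifts $g^e\in\St$ and acts on the Lie algebra by $g^e\in K$. Thus the deformation $F/C$ is a fixed point of $g^e$, and $g^e$ acts on the fiber of $\omega^m$ there by $g^{\pm em}$. This scalar is not $1$, because $g$ has infinite order. Hence $x$ vanishes at $F/C$, a contradiction.
\end{proof}

For Theorem~\ref{thm:C} we need a complement for elements of order $p$.

\begin{prop}\label{prop:orderp}
An element $g\in\St$ of order $p$ fixes no class $x\in\pi_{2p-2}E(L)$ with $x\equiv v_1\pmod p$.
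\end{prop}

\begin{proof}
The field $\mathbb Q_p(g)$ is totally ramified of degree $p-1$, and this degree divides $h$. It therefore has an extension $K$ which is totally ramified of degree $h$ over $\mathbb Q_p$. By the Skolem--Noether theorem we can embed $K$ in $D$ over $\mathbb Q_p(g)$.

Take $F$ and $j$ as in the preceding proof. A uniformizer $\pi$ of $K$ has height one. After multiplying $j$ by a power of $\pi$, we may assume that $j$ is an isomorphism. Then $F$ is a deformation fixed by $g$. The element $g$ acts on the fiber of $\omega^{p-1}$ by a primitive $p$th root of unity. So an invariant class $x$ vanishes at $F$. If $x\equiv v_1\pmod p$, it follows that $v(u_1)\geq v(p)$ at $F$.

On the other hand, the $p$-torsion points of $F$ of largest valuation are the $p-1$ nonzero $\pi$-torsion points, and each has valuation $v(\pi)/(p-1)$. The Newton polygon gives $v(u_1)=v(p)-v(\pi)<v(p)$.
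\end{proof}

\section{Finiteness of inertia groups}\label{sec:inertia}

\begin{thm}\label{thm:finite}
If $R$ satisfies condition (1) or (2) of Theorem~\ref{thm:A}, then all its inertia groups are finite.
\end{thm}

Power operations make $\pi_0$ of a $K(h)$-local $\Ei$-$E$-algebra into an algebra over Rezk's monad $\mathbb T$ \cite{Rez}. Burklund, Schlank, and Yuan proved that $\pi_0E(L)$ is the cofree $\mathbb T$-algebra on $L$ \cite[Theorem~3.4]{BSY}. In other words, for every $\mathbb T$-algebra $B$, reduction to the residue field gives a bijection
\begin{equation}\label{eq:cofree}
\Hom_{\mathbb T}(B,\pi_0E(L))\cong\Hom_{\pi_0E\text{-alg}}(B,L).
\end{equation}

\begin{lem}\label{lem:lift}
Every point $\xi\colon\K\to L$ lifts to a $\Delta_\xi$-equivariant homomorphism of $\pi_{2*}E$-algebras $\widetilde\xi\colon\pi_{2*}A\to\pi_{2*}E(L)$. In particular, $\widetilde\xi$ carries the image of $\pi_{2*}R$ into the $\Delta_\xi$-invariants.
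\end{lem}

\begin{proof}
The point $\xi$ makes $L$ an $\mathbb F_{p^h}$-algebra, and it defines a map of $\pi_0E$-algebras $\pi_0A\to L$. Let $\widetilde\xi$ be the corresponding $\mathbb T$-algebra map in \eqref{eq:cofree}.

An element $g\in\St$ acts compatibly on $E$, $A$, and $E(L)$ by $\Ei$-automorphisms. So $g^{-1}\widetilde\xi g$ is again a map of $\mathbb T$-algebras. Its reduction is $\xi g$, because $g$ acts trivially on $L$. If $g\in\Delta_\xi$, uniqueness gives $g^{-1}\widetilde\xi g=\widetilde\xi$. Finally, extend $\widetilde\xi$ to $\pi_{2*}A=\pi_0A\otimes_{\pi_0E}\pi_{2*}E$ by linearity.
\end{proof}

\begin{lem}\label{lem:v1}
Let $\alpha\in\pi_{2m-1}S^0$ have order $p$ and Adams--Novikov filtration exactly one. If $\alpha$ maps to zero in $\pi_*R$, then there is a class $x\in\pi_{2m}R$ whose image in $\pi_{2m}A$ is congruent modulo $p$ to $v_1^{m/(p-1)}$.
\end{lem}

\begin{proof}
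Lift $\alpha$ to $\widetilde\alpha\in\pi_{2m}(S^0/p)$. The Hurewicz image of $\widetilde\alpha$ in $BP_*/p$ is nonzero. Otherwise $\alpha$ would have filtration at least two, by the geometric boundary theorem. The primitives in $BP_*/p$ form the ring $\mathbb F_p[v_1]$. So after rescaling we may assume that this Hurewicz image is $v_1^{m/(p-1)}$.

Since $\alpha$ dies in $R$, the image of $\widetilde\alpha$ in $\pi_{2m}(R/p)$ lifts to a class $x\in\pi_{2m}R$. The difference $x-v_1^{m/(p-1)}$ vanishes in $\pi_{2m}(A/p)$, so it is divisible by $p$ in $\pi_{2m}A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $\xi$ be a point. In each case we find a class $x\in\pi_*R$ of nonzero even degree with $\widetilde\xi(x)\neq0$.

Under condition (1), take the square of the given unit. Under condition (2), the ring $R$ kills an element of order $p$ in some $J_k$. The group $J_k$ injects into the Adams--Novikov $1$-line \cite[Theorem~5.3.7]{Rav}, so Lemma~\ref{lem:v1} applies. The resulting class $x$ has $\widetilde\xi(x)$ congruent to a power of $v_1$, which is nonzero in $\pi_*E(L)/p$.

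By Lemma~\ref{lem:lift} and Theorem~\ref{thm:rigid}, the group $\Delta_\xi$ has no element of infinite order. So $\Delta_\xi\cap U_2$ is trivial, and $\Delta_\xi$ is finite.
\end{proof}

\section{The splitting}\label{sec:split}

In this section we assume that all inertia groups of $R$ are finite.

\begin{thm}\label{thm:split}
There are Sylow $p$-subgroups $G_1,\dots,G_r$ of inertia groups of $R$, and $R$-linear maps $\rho_a\colon R_{G_a}\to R$, such that $\sum_a\rho_a(1)=1$.
\end{thm}

We first descend functions from $\K$ to finite Galois extensions of $R$. We then use these functions to show that certain transfers are surjective.

\begin{lem}\label{lem:descend}
Let $U=U_i$, and let $t$ be even. The map $\pi_tR_U\to(\pi_tA/\n\pi_tA)^U$ is surjective.
\end{lem}

\begin{proof}
The group $U$ is torsion-free, so it meets every inertia group trivially. The rings $T_j$ have the same geometric points as $\K$. For every $i'\geq i$, Lemma~\ref{lem:trace} applied to $U/U_{i'}$ gives an element of $T_j^{U_{i'}}$ of trace one.

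Let $Y$ be a $T_j$-module with a discrete semilinear action of $U$. These elements of trace one show that
\begin{equation}\label{eq:acyclic}
H^s(U;Y)=\operatorname{colim}_{i'}H^s(U/U_{i'};Y^{U_{i'}})=0\qquad(s>0).
\end{equation}
In particular, the descent spectral sequence
\[
H^s(U;\pi_t(A\wedge M_j))\Longrightarrow\pi_{t-s}(R_U\wedge M_j)
\]
of the descendable map $E^{hU}\to E$ is concentrated on the $0$-line. Therefore
\[
\pi_t(R_U\wedge M_j)=\pi_t(A\wedge M_j)^U.
\]

Let $Y_j=\pi_tA/\ai_j\pi_tA$. This is a submodule of $\pi_t(A\wedge M_j)$. Apply \eqref{eq:acyclic} to the kernels of the surjections
\[
\cdots\longrightarrow Y_2\longrightarrow Y_1\longrightarrow\pi_tA/\n\pi_tA.
\]
We find that these maps remain surjective on $U$-invariants. So an invariant element of the last group lifts to $\lim_j\pi_t(R_U\wedge M_j)$. By the Milnor sequence it lifts to $\pi_tR_U$.
\end{proof}

\begin{cor}\label{cor:norm}
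Let $H\supset U_i$ be a subgroup of $\G$, and let $\bar z\in\K^H$. Then $\bar z^{\,|H/U_i|}$ lifts to $\pi_0R_H$.
\end{cor}

\begin{proof}
Lift $\bar z$ to $z\in\pi_0R_{U_i}$, and put $Q=H/U_i$. The composite
\[
S^0\xrightarrow{\ z^{\wedge Q}\ }(R_{U_i})^{\wedge Q}\longrightarrow R_{U_i}
\]
is Borel $Q$-equivariant, where the second map is the twisted multiplication. It defines a class in $\pi_0R_H$ which lifts $\prod_{g\in Q}g(z)$.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $H\supset U_i$ be a subgroup of $\G$. Let $P$ range over the Sylow $p$-subgroups of the groups $\Delta_\xi\cap H$. Then
\[
\pi_0R_H=\sum_P\tr_{PU_i}^H(\pi_0R_{PU_i}).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:trace} for the action of $H/U_i$ on $\K^{U_i}$, there is a finite sum
\[
1=\sum_a\tr_{P_aU_i}^H(\bar z_a),\qquad \bar z_a\in\K^{P_aU_i}.
\]
The ring $\K$ has characteristic $p$, so this equation remains true when each $\bar z_a$ is replaced by $\bar z_a^{\,p^c}$. These powers lift to $\pi_0R_{P_aU_i}$ by Corollary~\ref{cor:norm}. The sum of the transfers of the lifts is a unit by Lemma~\ref{lem:unit}. The right-hand side of the lemma is an ideal, so it is all of $\pi_0R_H$.
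\end{proof}

To pass from open subgroups to finite ones, we use the local rigidity of finite subgroups.

\begin{lem}\label{lem:conj}
Let $G$ and $P$ be finite $p$-subgroups of $\St$ with $P\subset GU_{i+c}$, where $i\geq2$. Then $wPw^{-1}\subset G$ for some $w\in U_i$.
\end{lem}

\begin{proof}
Let $\sigma\colon P\to GU_{i+c}/U_{i+c}\cong G$ be the projection, and set
\[
w=|P|^{-1}\sum_{f\in P}\sigma(f)f^{-1}\in D .
\]
Every summand lies in $U_{i+c}$, so $w\in U_i$. Reindexing the sum gives $\sigma(f)w=wf$ for all $f\in P$.
\end{proof}

Put $V=U_{2+c}$.

\begin{prop}\label{prop:functional}
Let $G\subset\St$ be a finite $p$-subgroup, and let $z\in\pi_0R_{GV}$. There is an $R$-linear map $\rho_z\colon R_G\to R$ with $\rho_z(1)=\tr_{GV}^{\G}(z)$. It can be chosen so that, for every even $n$ and every $y\in\pi_nE^{hG}$,
\begin{equation}\label{eq:value}
\rho_z(y)\equiv\sum_{g\in\G/GV}g(zy)\pmod{\n\pi_nA}.
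\end{equation}
\end{prop}

\begin{proof}
Consider the tower of groups $Z_i=\pi_0R_{GU_i}$, with the transfers as its structure maps. We claim that $Z_{i'}$ and $Z_{i+c}$ have the same image in $Z_i$ whenever $i'\geq i+c$.

By Lemma~\ref{lem:transfer}, the group $Z_{i+c}$ is generated by transfers from subgroups $PU_{i'}$, where $P\subset GU_{i+c}$ is a finite $p$-group. By Lemma~\ref{lem:conj}, such a subgroup is conjugate in $GU_i$ to a subgroup of $GU_{i'}$. So the image of its transfer to $Z_i$ lies in the image of $Z_{i'}$. This proves the claim.

The stable images therefore form a tower of surjections. Hence there are elements $z_i\in Z_i$, compatible under the transfers, with $z_2=\tr_{GV}^{GU_2}(z)$. Define $R$-linear maps
\[
\rho_i\colon R_{GU_i}\longrightarrow R,\qquad \rho_i(b)=\tr_{GU_i}^{\G}(z_ib).
\]
By the projection formula, $\rho_{i+1}$ restricts to $\rho_i$ up to $R$-linear homotopy. So these maps extend to a map $\rho_z$ on the $K(h)$-local colimit $R_G$. Its value on $1$ is $\tr_{GV}^{\G}(z)$.

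The class $y\iota\in\pi_n(R_G\wedge M_1)$ comes from $\pi_n(R_{GU_i}\wedge M_1)$ for some $i$. Hence
\[
\rho_z(y)\equiv\sum_{g\in\G/GU_i}g(z_iy)\pmod{\ai_1\pi_nA}.
\]
Modulo $\n$, the class $y$ is fixed by the pro-$p$ group $GU_2$. So modulo $\n$ this sum equals $\sum_{g\in\G/GU_2}g(z_2y)$, which equals the right-hand side of \eqref{eq:value}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
By Lemma~\ref{lem:transfer} for $H=\G$, we can write $1=\sum_a\tr_{G_aV}^{\G}(z_a)$, where the $G_a$ are Sylow $p$-subgroups of inertia groups. Take $\rho_a=\rho_{z_a}$.
\end{proof}

\section{Horizontal vanishing lines and periodicity}\label{sec:lines}

\begin{thm}\label{thm:inherit}
Suppose that all inertia groups of $R$ are finite. Then $\pi_*R$ contains a unit of nonzero degree, and parts (1)--(3) of Theorem~\ref{thm:B} hold.
\end{thm}

The next lemma will produce both periodicity classes and Thom classes. We write $X^\theta$ for the Thom spectrum of a vector bundle $\theta$ over a space $X$.

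\begin{lem}\label{lem:power}
Let $B^{hQ}\to B$ be a descendable $K(h)$-local Galois extension with finite group $Q$. There is an integer $m\geq1$ with the following property. If $\theta$ is a complex vector bundle over $X$ and $w\in B^{2t}(X^\theta)$ is $Q$-invariant, then $w^m\in B^{2tm}(X^{m\theta})$ lifts to $B^{hQ}$-cohomology.
\end{lem}

\begin{proof}
Consider the homotopy fixed point spectral sequences with $E_2$-terms $H^*(Q;B^*(X^{a\theta}))$ for $a\geq1$. By descendability there is an integer $N$, independent of $X$ and $\theta$, such that every class on the $0$-line that survives $d_2,\dots,d_N$ lifts to $B^{hQ}$-cohomology.

The Thom diagonals pair these spectral sequences with one another. A permutation of the summands of $a\theta$ is homotopic to the identity through bundle automorphisms, because $U(a)$ is connected. So the Leibniz rule gives
\[
d_r(y^a)=a\,y^{a-1}d_r(y)
\]
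for a class $y$ of even degree on the $0$-line. All groups in positive filtration are killed by $|Q|$. Therefore $m=|Q|^N$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inherit}]
\emph{A unit of nonzero degree.} The class $u$ is $U_2$-invariant modulo $\m$. By Lemmas~\ref{lem:descend} and~\ref{lem:unit}, there is a unit $u'\in\pi_2R_{U_2}$. The product of its conjugates under $Q=\G/U_2$ is an invariant unit of degree $2|Q|$. Apply Lemma~\ref{lem:power} to the descendable extension $R\to R_{U_2}$, with $X$ a point. A power of this product lifts to $\pi_*R$, and the lift is a unit by Lemma~\ref{lem:unit}.

\emph{Part (1).} By Theorem~\ref{thm:split}, the map $\pi_*R\to\prod_a\pi_*R_{G_a}$ is injective. The unit of $R_{G_a}$ factors through $E^{hG_a}$.

\emph{Part (2).} Let $Y$ be a $K(h)$-local $R$-module. By Theorem~\ref{thm:split}, it is a retract of $\prod_aY\otimes E^{hG_a}$. So it suffices to treat $Y\otimes E^{hG}$, where $G$ is one of the $G_a$.

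By \eqref{eq:factor}, for every $E^{hG}$-module $Y'$ the map $Y'\to Y'\otimes E$ factors through $Y'\to Y'\otimes_{E^{hG}}E$. Hence the Amitsur resolution for $E^{hG}\to E$ is also an $E$-based Adams resolution. It follows that, from the $E_2$-page on, the Adams spectral sequence of $Y\otimes E^{hG}$ is the $G$-homotopy fixed point spectral sequence of $Y\otimes E$.

If $G$ is trivial, this spectral sequence is concentrated on the $0$-line. Otherwise $G$ is cyclic or $Q_8$, and it contains $-1$. The Borel $G$-spectrum $Y\otimes E$ is a module over $E$. It is therefore a module over $(N_{C_2}^G\bar v_h)^{-1}BP^{(\!(G)\!)}$, by the Real orientation of Hahn and Shi \cite{HaS}. The homotopy fixed point spectral sequence of any such module has a strong horizontal vanishing line of filtration $N_{h,G}$ \cite[Corollary~6.3]{DLS}.

\emph{Part (3).} We may assume that $R\neq0$, so that $n$ is even. Let $\mathfrak p$ be a maximal ideal of $\pi_0R$. The homomorphism $\pi_0R\to\K$ is integral by Corollary~\ref{cor:norm}. Its kernel lies in the Jacobson radical by Lemma~\ref{lem:unit}. So $\mathfrak p$ is the kernel of a point $\xi$.

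Let $\Delta=\Delta_\xi$, let $G$ be a Sylow $p$-subgroup of $\Delta$, and let $y\in\pi_nE^{h\Delta}$ be a unit. Extend $\xi$ to $\pi_{2*}A$ by setting $\xi(u)=1$. For $\bar z\in\K^{GV}$, choose a lift $z\in\pi_0R_{GV}$ of $\bar z^{\,|G|}$, using Corollary~\ref{cor:norm}. By \eqref{eq:value},
\[
\xi(\rho_z(y))=\sum_{g\in\G/GV}\xi(gy)\,\xi(g\bar z)^{|G|}.
\]
As a function of $\bar z$, this is a linear combination of ring homomorphisms $\K^{GV}\to L$. By \eqref{eq:orbits}, the homomorphism $\bar z\mapsto\xi(\bar z)^{|G|}$ occurs exactly for $g\in\Delta V/GV$. Its coefficient is therefore $[\Delta:G]\,\xi(y)$, which is nonzero.

By independence of characters, some $x=\rho_z(y)\in\pi_nR$ has $\xi(x)\neq0$. The same argument for $y^{-1}$ gives $x'\in\pi_{-n}R$ with $\xi(x')\neq0$. Then $xx'\notin\mathfrak p$. So the ideal $\pi_nR\cdot\pi_{-n}R$ lies in no maximal ideal.
\end{proof}

\section{Orientations of real vector bundles}\label{sec:orient}

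\begin{prop}\label{prop:orient}
Suppose that $R\to\prod_aR_{G_a}$ has an $R$-linear retraction. Then a vector bundle that is orientable for every $E^{hG_a}$ is $R$-orientable.
\end{prop}

\begin{proof}
We may assume that the base is connected. Choose $E^{hG_a}$-Thom classes $w_a$ which restrict to $1$ on a fixed fiber, and regard them as classes in $R_{G_a}$-cohomology. Let $\rho_a$ be the components of the retraction. The class $\sum_a\rho_a(w_a)$ restricts to $\sum_a\rho_a(1)=1$ on that fiber, so it is a Thom class.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Theorem~\ref{thm:finite} gives $(1)\Rightarrow(5)$ and $(2)\Rightarrow(5)$. Theorem~\ref{thm:split} gives $(5)\Rightarrow(4)$, with the stated choice of groups. Theorem~\ref{thm:inherit} gives $(5)\Rightarrow(1)$.

For $(4)\Rightarrow(3)$, Proposition~\ref{prop:orient} reduces us to the case $R=E^{hG}$ with $G$ finite. Let $\gamma$ be a real vector bundle, so that $2\gamma$ underlies the complex bundle $\gamma\otimes\mathbb C$. Choose an $E$-Thom class for $2\gamma$ which restricts to $1$ on the fibers. The product of its $G$-conjugates is an invariant Thom class for $2|G|\gamma$. By Lemma~\ref{lem:power}, its $m$th power lifts to $E^{hG}$-cohomology, where $m$ does not depend on $\gamma$. On each fiber the lift restricts to a class that becomes $1$ in $\pi_0E$, and such a class is a unit. So $2m|G|\gamma$ is orientable.

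For $(3)\Rightarrow(2)$, let $\gamma$ be a bundle over a sphere of dimension at least two. Up to suspension, the Thom spectrum of $d\gamma$ is the cofiber of $d\cdot J(\gamma)$. An $R$-orientation of $d\gamma$ therefore shows that $d\cdot J(\gamma)$ maps to zero in $\pi_*R$. So $R$ kills $dJ_k$ for every $k$. The cyclic groups $J_k$ have unbounded order, so $dJ_k\neq0$ for some $k$.

This proves Theorem~\ref{thm:A}. Theorem~\ref{thm:B} now follows from Theorem~\ref{thm:inherit}, Theorem~\ref{thm:split}, and Proposition~\ref{prop:orient}.
\end{proof}

\begin{thm}\label{thm:alpha}
If $\alpha_1$ maps to zero in $\pi_*R$, then $R\to R\otimes E$ has an $R$-linear retraction, and $R$ is complex orientable.
\end{thm}

\begin{proof}
Lemma~\ref{lem:v1} gives a class $x\in\pi_{2p-2}R$ whose image in $\pi_*A$ is congruent to $v_1$ modulo $p$. For every point $\xi$, the group $\Delta_\xi$ fixes $\widetilde\xi(x)$. By Theorem~\ref{thm:rigid} and Proposition~\ref{prop:orderp}, this group is finite and has order prime to $p$. So all the groups $G_a$ in Theorem~\ref{thm:split} are trivial, and $\sum_a\rho_a$ is the required retraction. Now apply Proposition~\ref{prop:orient} to the tautological line bundle.
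\end{proof}

\begin{cor}\label{cor:two}
Let $h=2$, and suppose that $R$ kills a nonzero element of some $J_k$. Then every string bundle is $R$-orientable, and $R$ kills the image of $J$ in all stems $\geq7$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:B}, it suffices to orient string bundles over $E^{hG}$ for every finite $p$-subgroup $G\subset\St$. If $p\geq5$, then $G$ is trivial, and every oriented bundle is $E$-orientable.

If $p\leq3$, then over $\overline{\mathbb F}_p$ the group $G$ is conjugate to a group of automorphisms of the supersingular elliptic curve (see \cite{Hew}). So $E(\overline{\mathbb F}_p)^{hG}$ is a $TMF$-algebra, and it orients string bundles by \cite{AHR}. The ring $E(\overline{\mathbb F}_p)$ is obtained from $E$ by completed base change along the split inclusion of the spherical Witt vectors of $\mathbb F_{p^2}$ into those of $\overline{\mathbb F}_p$. Hence $E^{hG}\to E(\overline{\mathbb F}_p)^{hG}$ has an $E^{hG}$-linear retraction. The orientations descend along it as in Proposition~\ref{prop:orient}.

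The last assertion follows because every bundle over a sphere of dimension at least $8$ is a string bundle.
\end{proof}

We finish with the other side of the dichotomy. It shows that one automorphism of infinite order is enough to detect all of the groups $J_k$.

\begin{cor}
Let $H\subset\G$ be an infinite closed subgroup. Then every $J_k$ injects into $\pi_*E^{hH}$, and every element of nonzero degree in $\pi_*E^{hH}$ is nilpotent. Moreover, there is no $d\geq1$ such that the $d$-fold direct sum of every real vector bundle is $E^{hH}$-orientable.
\end{cor}

\begin{proof}
The inertia groups of $E^{hH}$ are the conjugates of the infinite group $H\cap\St$. So Theorem~\ref{thm:A} gives the first and last assertions.

The group $H\cap U_2$ contains an element of infinite order. By Theorem~\ref{thm:rigid}, every class of nonzero degree in $\pi_*E^{hH}$ maps to zero in $\pi_*E$. The kernel of $\pi_*E^{hH}\to\pi_*E$ is a nilpotent ideal, because $E^{hH}\to E$ is descendable.
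\end{proof}

\end{document}
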